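\documentclass[11pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Condition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{On SLE with non-constant $\kappa$ obtained by gluing\\ percolation to the Ising model}
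\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We colour the triangular lattice by critical percolation above a line and by the critical Ising model below it. We prove that the Dobrushin interface of this model has a conformally invariant scaling limit. The limit is a Loewner curve whose driver has diffusivity $6$ while the tip is above the line and $3$ while it is below. This answers a question of A.~Sep\'ulveda recorded by Margarint, Shekhar and Yuan. The main step is to show that crossing events forget the microscopic rule by which the two models are joined. This follows from a two-point observable which is antiholomorphic in the Ising half and holomorphic in the percolation half.
\end{abstract}

\section{Introduction}\label{intro}

Loewner's equation encodes a curve growing from the boundary of a simply connected domain by a real driving function $W$, see \cite{Law}. For the scaling limit of a critical lattice interface one expects $W=\sqrt\kappa B$, where $B$ is a Brownian motion and the constant $\kappa$ is characteristic of the model. This is a theorem with $\kappa=6$ for site percolation on the triangular lattice \cite{Smi01,CN}, and with $\kappa=3$ for the Ising model \cite{CS,CDHKS}.

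Margarint, Shekhar and Yuan \cite{MSY} studied Loewner chains driven by semimartingales whose diffusivity $\kappa_t$ is random and varies in time. They proved that such chains are generated by curves when $\kappa_t$ is bounded, stays away from $8$ on one side, and the drift has finite energy. In their last section they record a question of A.~Sep\'ulveda: what is the scaling limit when percolation in one half-plane is stitched to the Ising model in the other? They expected that the limit, if there is one, is an SLE with non-constant $\kappa$. We address the two parts of this question.

\begin{enumerate}
\item Does the interface of the glued model have a scaling limit?
\item Is the limit conformally invariant, and what is the diffusivity of its driver?
\end{enumerate}

We identify the sites of the triangular lattice $\delta(\Z+e^{i\pi/3}\Z)$ with hexagons. A site is \emph{upper}, \emph{lower} or a \emph{seam site} according to whether it lies above, below or on $\R$.

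\begin{condition}\label{cond}
$D$ is a bounded Jordan domain whose boundary meets $\R$ in exactly two points, and $a,b\in\partial D$ satisfy $\Im a<0<\Im b$. The domains $D^\delta$ are simply connected unions of hexagons which meet the seam in one interval. Their boundaries converge uniformly to $\partial D$ as curves, and carry marked vertices $a^\delta\to a$ and $b^\delta\to b$.
\end{condition}

Colour the sites bordering $D^\delta$ with $+$ on the left arc from $a^\delta$ to $b^\delta$, and with $-$ on the right arc. Fix $p\in(0,1)$. The three kinds of sites of $D^\delta$ are coloured independently of each other, as follows.
\begin{itemize}
\item The upper sites are i.i.d.\ and uniform in $\{+,-\}$.
\item The seam sites are i.i.d., equal to $+$ with probability $p$.
\item The lower sites follow the critical Ising model. That is, a colouring has weight $\theta^{n}$, where $\theta=1/\sqrt3$ and $n$ counts the pairs of adjacent lower sites, boundary sites included, with different colours.
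\end{itemize}
For $p=1/2$ this is just the nearest-neighbour Ising model with critical couplings below the line and zero couplings elsewhere. Let $\gamma^\delta$ be the interface from $a^\delta$ to $b^\delta$. Curves are compared in the uniform metric up to reparametrisation.

\begin{theorem}\label{thm1}
Assume Condition \ref{cond}.
\begin{enumerate}
\item As $\delta\to0$, the interface $\gamma^\delta$ converges in law to a curve $\gamma$ which has a continuous Loewner driving function. The law of $\gamma$ depends only on $(D,a,b)$. In particular it does not depend on $p$.
\item Let $(D',a',b')$ also satisfy Condition \ref{cond}, and let $\phi\colon(D,a,b)\to(D',a',b')$ be conformal with $\phi(D\cap\R)=D'\cap\R$. Then $\phi(\gamma)$ has the law of the limit in $D'$.
\item Let $W$ be the driver of $\gamma$ in a conformal chart $(D,a,b)\to(\HH,0,\infty)$, and parametrise $\gamma$ by capacity. Put $\kappa(z)=6$ for $\Im z>0$ and $\kappa(z)=3$ for $\Im z<0$. For every $t>0$, on the event $\{\gamma_t\in D\setminus\R\}$,
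\[
\bigl(\eps^{-1}(W_{t+\eps^2u}-W_t)\bigr)_{u\ge0}\longrightarrow\bigl(\sqrt{\kappa(\gamma_t)}\,B_u\bigr)_{u\ge0}\qquad(\eps\to0)
\]
in law, jointly with $\gamma|_{[0,t]}$. Here $B$ is a Brownian motion independent of $\gamma|_{[0,t]}$.
\end{enumerate}
\end{theorem}

The limits of the two halves do not obviously determine the limit of $\gamma^\delta$. The interface crosses the line at all scales, and microscopic decisions made there could have a macroscopic effect. Our second theorem says that they do not. A \emph{quad} is a Jordan domain with four boundary points $a_1,\dots,a_4$ in counterclockwise order. We approximate it by lattice quads whose boundaries converge uniformly. It is \emph{crossed} if a $+$ path inside it joins the sides $a_2a_3$ and $a_4a_1$.

\begin{theorem}\label{thm2}
Let $Q_1,\dots,Q_m\subset D$ be quads whose boundaries meet $\R$ in finitely many points, and let $\eps>0$. There is a random colouring $s$ of $D\cap\R$ with finitely many changes of colour, independent of the configuration and with a law not depending on $\delta$, such that
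\[
\limsup_{\delta\to0}\P\bigl[\text{recolouring the seam by $s$ changes whether some $Q_i$ is crossed}\bigr]\le\eps .
\]
\end{theorem}

We comment on the relation of these results to earlier work.

\begin{itemize}
\item The closest result is the gluing theorem of Schramm and Smirnov \cite{SS}, with percolation on both sides. It rests on the fact that the bulk four-arm exponent exceeds $1$. Here the arm exponents at the line are not those of either model, so that input is missing.

\item In physics the line is a renormalisation group domain wall, since percolation is the high temperature limit of the Ising model. Gaiotto \cite{Gai} proposed an algebraic description of such walls between consecutive minimal models, and \cite{CFG} tests it numerically. We know of no earlier proof of a scaling limit for an interface passing between two universality classes.

\item The Ising half has a free boundary along the line. On the square lattice, interfaces with free boundary conditions were treated in \cite{HK,Izy,BDH}. We need the triangular lattice, and give the adaptation in Section \ref{finite}.

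\item Theorem \ref{thm1}(c) is a local statement. We do not prove that $W$ is a semimartingale across the visits of $\gamma$ to the line.
\end{itemize}

\subsection{Sketch of ideas behind the proofs}

Colour a segment of the seam with $+$, except for sparse $-$ intervals which we call \emph{doors}. The doors have length $\rho$ and Poisson intensity $\lambda\rho^{-1/2}$. The half-plane one-arm exponents of the two models are $1/3$ and $1/6$, and these add up to $1/2$. Hence, as $\rho\to0$, a macroscopic $-$ path needs only boundedly many doors. The true seam can imitate each of them. So this colouring $s$ is at least as favourable to $+$ crossings as the true seam, and its negative $-s$ is at most as favourable. It remains to show that $s$ and $-s$ give the same crossings when $\lambda$ is large.

We pass from $-s$ to $s$ by moving a junction along the line. If a crossing appears on the way, then with positive probability a door placed at the junction would be pivotal. Proposition \ref{sumrule} bounds a weighted sum of such pivotal probabilities, uniformly over all colourings of the seam. It shows that the crossing appears with probability $O(1/\lambda)$, up to end effects.

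That proposition comes from an observable $\Phi(z,w)$ with one strand end $z$ in the Ising half and one strand end $w$ in the percolation half. In $z$ it is a variant of Smirnov's fermion \cite{Smi06,CS}. In $w$ it is a variant of the observable of Khristoforov and Smirnov \cite{KhS}. The new point is that a single weighting of link patterns makes $\Phi$ antiholomorphic in $z$ and holomorphic in $w$. Thus $\Phi(\bar\zeta,\zeta+t)$ is holomorphic in $\zeta$, and its integral along the line can be moved into the bulk. On the line its imaginary part is, to leading order, a sum of pivotal terms which all have the same sign. The weighting is a Kauffman bracket \cite{Kau}. We were led to it by the description of parafermions as non-local currents \cite{IWWZ} and by the folded currents of \cite{Gai}.

\subsection{Organization of the paper}

Section \ref{prem} collects known results and crossing estimates. Theorem \ref{thm2} is proved in Section \ref{proof2}. Sections \ref{obs}--\ref{pivsec} treat the observable, and Sections \ref{doors}--\ref{concl} treat the doors. Theorem \ref{thm1} is deduced in Section \ref{proof1}.

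\section{Preliminaries}\label{prem}

We write $x\lesssim y$ for $x\le Cy$, and $x\asymp y$ if also $y\lesssim x$. The constants $c,C>0$ may change between lines. Roundings of order $\delta$ are omitted. Balls and annuli are denoted by $B(x,r)$ and $A(x;r,R)$.

The upper sites and the lower sites form the two \emph{halves}. The seam belongs to neither. A \emph{half-annulus} is the part of $A(x;r,R)$, $x\in\R$, in one half. An \emph{arch over $x$} is a simple path in one half whose ends, its \emph{feet}, touch the seam on opposite sides of $x$. An \emph{arm} is a monochromatic path across an annulus or half-annulus. An interface of one half stops when it reaches the seam. A half-annulus contains a monochromatic arch if and only if no interface crosses it.

A \emph{seam edge} separates two seam sites, and is identified with its midpoint $x\in\R$. We write $\sigma_x$ for the colour of the lower site directly below it. A \emph{wall} is a seam edge where the colour of the seam changes.

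The model has the domain Markov property and satisfies the FKG lattice condition. We use the resulting monotonicity in boundary conditions throughout. We also use the following results.

\begin{itemize}
\item[(P)] Percolation satisfies the RSW estimates. In Jordan domains with finitely many changes of boundary colour, its interfaces converge jointly to a conformally invariant limit, which is SLE$_6$ for two changes \cite{Smi01,CN}. The probability of an arm in a half-annulus is $(r/R)^{1/3+o(1)}$ \cite{SW}. By Cardy's formula its limit as $\delta\to0$ is $\asymp(r/R)^{1/3}$. Likewise, the cluster of a monochromatic arch over $u$ at distance $d$ from $u$ touches $(u,u+h)$ with limiting probability $\asymp(h/d)^{1/3}$, for $h\le d/2$.

\item[(I1)] For the critical FK-Ising model on the triangular or hexagonal lattice, a rectangle of given shape is crossed with probability in $[c,1-c]$, under any boundary condition. See \cite{DHN}, and \cite[Theorem 1.3]{Park} for isoradial lattices.

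\item[(I2)] On the same lattices, the FK fermionic observable of a Dobrushin domain is $O((\delta/d)^{1/2})$ at distance $d$ from the boundary, and its increments between neighbouring edges are $O((\delta/d)^{3/2})$ \cite[Theorem 3.12]{CS}. Comparing its boundary values with harmonic measure \cite{DHN,CS,Park} gives
\begin{equation}\label{mag}
\E[\sigma_x\mid\alpha\text{ is }+]\asymp(\delta/\dist(x,\alpha))^{1/2}\quad\text{for every lower arch $\alpha$ over $x$.}
\end{equation}
Let the domains converge in the Carath\'eodory sense, and let $g$ map the limit onto $\HH$ and the corners to points $x_j$. Then $\delta^{-1/2}$ times the observable converges to a constant times
\[
\Bigl(g'\,\frac{x_1-x_0}{(g-x_0)(g-x_1)}\Bigr)^{1/2}
\]
\cite[Theorem A]{CS}. With four arcs, alternately wired and free, take the solution of the same discrete boundary value problem which vanishes at $x_0$ and has unit value at the next corner $x_1$. Then the limit is the same constant times
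\[
\Bigl(g'\,\frac{(g-x_0)(x_1-x_2)(x_1-x_3)}{(x_1-x_0)(g-x_1)(g-x_2)(g-x_3)}\Bigr)^{1/2},
\]
see \cite[Theorem 6.1 and its proof]{CS}.

\item[(I3)] The Dobrushin spin interface converges to SLE$_3$ \cite{CS,CDHKS,KS}. An SLE$_3$ in $(\HH,0,\infty)$ comes within $\eps$ of the point $1$ with probability $\lesssim\eps^{5/3}$ \cite{AK}.
\end{itemize}

\begin{lemma}\label{rsw}
\begin{enumerate}
\item A half-annulus of given shape contains a $+$ arch with probability at least $c$, whatever the colours outside it. The same holds for circuits in annuli disjoint from the seam. Hence an arm across $A(x;r,R)$ in one half has probability $\lesssim(r/R)^c$.
\item The laws of the colours in one half of $B(x,r)$, given any two colourings outside $B(x,2r)$, have densities with respect to each other in $[c,C]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the lower half needs an argument. For (a) we may take $-$ boundary conditions. By (I1), with probability at least $c$ the FK configuration contains an open arch between two dual arches. Its cluster is then coloured $+$ with probability $1/2$.

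For (b), let $\mu^+$ and $\mu$ be the laws in the half-ball given $+$ and given an arbitrary outer colouring. The ratio $\mu^+/\mu$ is increasing in the configuration, so it is extremal at the two constant configurations. Conditioning on the outermost $+$ arch in $A(x;r,2r)$ gives $\mu(\text{all}+)\ge c\mu^+(\text{all}+)$. In the same way $\mu^+(\text{all}-)\ge c\mu(\text{all}-)$.
\end{proof}

We refer to (b) as \emph{mixing}. It lets us multiply estimates in well-separated concentric annuli.

\begin{lemma}\label{twoarm}
Whatever the colours outside $B(x,R)$, a given half of $A(x;r,R)$ is crossed by an interface with probability $\lesssim r/R$, and by two interfaces with probability $\lesssim(r/R)^{1+c}$.
\end{lemma}

\begin{proof}
By mixing we may use the translation invariant measure on the whole half-plane. Let $R\ge100r$, and let $N$ be the number of crossing interfaces. Fix a possible crossing $\eta$ and condition on the colours adjacent to it, say $-$ on its left and $+$ on its right. By monotonicity and Lemma \ref{rsw}(a), with probability at least $c$ the set $A(x;2r,4r)$ contains a $-$ path from the seam to the left side of $\eta$ and a $+$ path from its right side to the seam. Then $\eta$ is the only crossing, and its inward continuation ends in $[x-4r,x+4r]$. Summing over $\eta$,
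\[
c\,\E N\le\P\bigl[\text{an interface of diameter at least $R/2$ ends in }[x-4r,x+4r]\bigr].
\]
In particular $\E N\le1/c$. Used at scale $R$, this bounds the expected number of such endpoints in an interval of length $R$. Translation invariance now gives $\E N\lesssim r/R$.

For the second claim, condition on the leftmost crossing interface, with $+$ on its right, say. A second crossing requires a $-$ arm to the right of it. By monotonicity this has probability $\lesssim(r/R)^c$.
\end{proof}

\begin{lemma}\label{circuit}
Fix the colours of the seam, and suppose that at least a fraction $q>0$ of each of the intervals $x\pm[1.45r,1.55r]$ is $+$. Whatever the colours outside $A(x;r,2r)$, with probability at least $c(q)$ this annulus contains a $+$ circuit around $x$ with exactly one seam site on each side of $x$.
\end{lemma}

\begin{proof}
Let $\pi(k,l)$ be the probability that both halves of $A(0;k,l)$ contain a $+$ arm. By Lemma \ref{rsw} and FKG it is quasi-multiplicative. By \eqref{mag}, an FK arm in the lower half has probability $\gtrsim(k/l)^{1/2}$. With (P) this gives $\pi(k,l)\gtrsim(k/l)^{9/10}$.

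Let $N$ count the $+$ sites of $x+[1.45r,1.55r]$ with $+$ arms to distance $r/4$ in both halves. Then $\E N\gtrsim q(r/\delta)\pi(\delta,r)$, and
\[
\E N^2\lesssim\frac r\delta\sum_{1\le j\le r/\delta}\frac{\pi(\delta,r)^2}{\pi(j\delta,r)}\lesssim\Bigl(\frac r\delta\,\pi(\delta,r)\Bigr)^2 .
\]
So $N>0$ with probability at least $c(q)$, and the same holds on the left of $x$. By FKG we can add $+$ arches in both halves of $A(x\pm1.5r;0.1r,0.2r)$ and of $A(x;1.45r,1.55r)$. These complete the circuit.
\end{proof}

It follows that for the i.i.d.\ seam an arm across any annulus $A(z;r,R)$ has probability $\lesssim(r/R)^c$, whatever the colours outside it.

\section{Proof of Theorem \ref{thm2}}\label{proof2}

Until Section \ref{concl} we work locally. Let $I=[-1,1]$ and $\Lambda=B(0,4)$, and let $Q$ be a lattice quad containing $\Lambda$. The colours outside $\Lambda$ and those of the seam outside $I$ are fixed. These data are arbitrary and may depend on $\delta$, and no constant depends on them. For a colouring $s$ of $I$, let $f(s)$ be the indicator that $Q$ is crossed.

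When drawing interfaces we regard the sides $a_2a_3$ and $a_4a_1$ as $+$, and the other two sides as $-$. Two interfaces then pair the corners, as $\{a_1a_2,a_3a_4\}$ if $f=1$ and as $\{a_2a_3,a_4a_1\}$ if $f=0$.

Let $U\subset(-1,1)$ be a finite set of even cardinality, not depending on $\delta$. Put
\begin{equation}\label{junction}
s(t)=(-1)^{\#(U\cap[-1,t])},\qquad s_v(t)=\begin{cases}s(t),&t<v,\\-s(t),&t>v.\end{cases}
\end{equation}
We call $v$ the \emph{junction}. Note that $s_{-1}=-s$ and $s_1=s$, and that for $u\in U$ the colouring $s_u$ has no wall at $u$.

\subsection{The two-point observable}\label{obs}

Call an edge of the hexagonal lattice \emph{frozen} if it does not border an upper or lower site of $\Lambda$. Among the seam edges inside $I$ we occupy exactly those of $U$. The other frozen edges are occupied if they are interface edges when $I$ is $+$ at its left end and $-$ at its right end. By parity, no colouring produces this pattern.

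Let $z$ and $w$ be midpoints of edges in the lower and the upper half of $\Lambda$. Let $\mathcal C(z,w)$ be the collection of sets $\omega$ of half-edges which agree with the frozen pattern, have degree $1$ at $z$ and $w$, and have even degree at all other vertices and midpoints of $\Lambda$. Such a set consists of loops and three \emph{strands}, which pair the six points $a_1,\dots,a_4,z,w$.

We also allow $z$ to be a seam edge $x\in I\setminus U$, whose lower half is then occupied. Likewise $w$ may be a seam edge $y$, whose upper half is then occupied. An element of $\mathcal C(x,y)$ is an ordinary colouring of both halves, in which the lower half sees the seam $s_x$ and the upper half sees the seam $s_y$.

\smallskip
\emph{The label.} Joining $z$ to $w$ turns the three strands into a pairing of the corners. Put
\[
\nu(\omega)=\begin{cases}1&\text{for the pairing }\{a_1a_2,a_3a_4\},\\0&\text{for the pairing }\{a_2a_3,a_4a_1\},\\ e^{i\pi/3}&\text{if the strands from $z$ and $w$ end in }\{a_1,a_3\},\\ e^{-i\pi/3}&\text{if they end in }\{a_2,a_4\}.\end{cases}
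\]

\emph{The phase.} Start from the fixed colours below $\Lambda$ and change colour across $\omega$. This gives a colouring $\sigma$ of the lower half which changes sign when continued around $z$. Hence $\sigma(q)\sqrt{(q-z)/i}$ is single valued in $q$. Let $\chi(\omega)$ be the limit of its phase as $q\to z$ along the right side of the strand leaving $z$. We choose the branch continuously in $z$, so that $\chi$ is the colour on both sides of $z$ when $z$ lies in the top row of the lower half and its strand leaves upwards.

\smallskip
Let $|\omega|$ be half the number of occupied half-edges between lower sites. Let $Z$ be the total weight of the colourings of both halves of $\Lambda$. Define
\[
\Phi(z,w)=\frac1Z\sum_{\omega\in\mathcal C(z,w)}\theta^{|\omega|}\chi(\omega)\nu(\omega).
\]

\begin{lemma}\label{CR}
Let $\tau=e^{2\pi i/3}$, and let $e_0,e_1,e_2$ be the midpoints of the edges at a vertex $v$, in counterclockwise order. Then
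\[
\sum_k\tau^{k}\,\Phi(z,e_k)=0\qquad\text{or}\qquad\sum_k\tau^{-k}\,\Phi(e_k,w)=0,
\]
according to whether the three sites at $v$ are upper or lower.
\end{lemma}

\begin{proof}
Group the configurations into triples $\omega_0,\omega_1,\omega_2$ which agree except on the half-edges at $v$, where $\omega_k$ has its source at $e_k$. Either one or three strands arrive at $\{e_0,e_1,e_2\}$ from outside.

Suppose that one arrives, say at $e_0$. The three labels agree. In the upper half so do the weights and phases, and $\sum_k\tau^k=0$. In the lower half, $\omega_1$ and $\omega_2$ have an extra factor $\theta$, and their phases are $e^{-i\pi/6}\chi(\omega_0)$ and $e^{i\pi/6}\chi(\omega_0)$. The sum is therefore a multiple of $1+2\theta\cos(5\pi/6)=0$.

Suppose that three arrive. In $\omega_k$ the strand at $e_k$ stops and the other two are joined, so the weights agree. We claim that
\begin{equation}\label{triangle}
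\nu(\omega_0)+\tau\nu(\omega_1)+\tau^2\nu(\omega_2)=0 .
\end{equation}
If two of the strands are connected to each other outside, or if one of them leads to the other source, then the three pairings of the corners coincide and are planar. Otherwise the other source is linked to some $a_m$, and the three strands lead to $a_{m+1},a_{m+2},a_{m+3}$ in counterclockwise order. The labels are then $(1,e^{i\pi/3},0)$ for odd $m$ and $(0,e^{-i\pi/3},1)$ for even $m$. Both triples are positively oriented equilateral triangles, which proves \eqref{triangle}.

This settles the upper half. In the lower half, passing from one strand to the next changes the sign of $\sigma$ and multiplies the square root by $e^{i\pi/3}$. Hence $\chi(\omega_k)=\tau^{2k}\chi(\omega_0)$, and \eqref{triangle} gives $\sum_k\tau^{-k}\chi(\omega_k)\nu(\omega_k)=0$.
\end{proof}

\subsection{Scaling limit of the observable}

First fix the upper part of $\omega$. Then $\nu$ is a function of the way in which the strands in the lower half of $\Lambda$ pair their ends. The next lemma holds for any such function with $|\nu|\le1$ satisfying \eqref{triangle}, and for any frozen pattern of the right parity. Let $\Psi(z)$ be the sum of $\theta^{|\omega|}\chi\nu$ over the lower parts, divided by the lower partition function $Z^-$. For a seam edge $x$, write $\nu(x)$ for the label when $z=x$. Let $\mathcal R=(-1,1)\times(0,\frac12)$ and $d(x)=\dist(x,U\cup\partial I)$.

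\begin{lemma}\label{limit}
Even after conditioning on the colours outside $B(x,d(x))$,
\begin{equation}\label{bdry}
|\E[\sigma_x\nu(x)]|\lesssim(\delta/d(x))^{1/2}.
\end{equation}
Along subsequences, $\delta^{-1/2}\Psi(\bar\zeta)$ converges weakly to a holomorphic function on $\mathcal R$ of modulus $\lesssim(\Im\zeta)^{-1/2}$. Its distributional boundary value on $(-1,1)$ is the weak limit of $(\theta/\delta)^{1/2}\E[\sigma_x\nu(x)]$. The constants do not depend on $U$.
\end{lemma}

\begin{proof}
\emph{Step 1: bulk estimates.} Let $y=|\Im z|$, and let $z'$ be a neighbour of $z$. We show that
\begin{equation}\label{bulk}
|\Psi(z)|\lesssim(\delta/y)^{1/2},\qquad|\Psi(z)-\Psi(z')|\lesssim(\delta/y)^{3/4}.
\end{equation}
The sets $\omega$ are high temperature graphs of the critical Ising model on the hexagonal lattice. Let $m(r)$ be the wired one-arm probability to distance $r$ in the FK representation of that model. Let $Z(z)$ be the total weight of the lower parts with source $z$. Adding modulo $2$ a path from $z$ straight up to the seam writes $Z(z)/Z^-$ as the mean of a positive function of the colours in $B(\Re z,2y)$. By mixing we may compute this mean with $+$ outside $B(\Re z,4y)$. It is then, up to a constant, the FK probability that $z$ is connected to the seam. Hence
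\begin{equation}\label{Zz}
Z(z)\lesssim m(y)Z^- .
\end{equation}

Fix $\omega$ outside $B=B(z,y/2)$, together with all strands in $B$ that join two points of $\partial B$. These data determine $\nu$. Removing the fixed strands leaves a simply connected component $\Omega\ni z$, which the strand of $z$ enters at a given point $o$. Let $d=\dist(z,\partial\Omega)\vee\delta$. Let $F(z)$ and $Z_\Omega(z)$ be the sums of $\theta^{|\omega|}\chi$ and of $\theta^{|\omega|}$ over the configurations in $\Omega$. Let $Z_\Omega$ be the partition function of $\Omega$ without sources.

Up to a constant phase, $\overline F$ is the spin observable of \cite{CS}. Divided by $Z_\Omega$, it is also the FK observable of $\Omega$ whose wired arc is reduced to $o$, since both are the same order--disorder correlation, see \cite{CCK}. Explore the FK interface from $o$ until it reaches $B(z,d/2)$. If it never does, it contributes nothing. Otherwise we apply (I2) in the remaining Dobrushin domain. By (I1) and FKG,
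\[
\P^{\mathrm{FK}}_\Omega[o\leftrightarrow B(z,d/2)]\lesssim\frac{\P^{\mathrm{FK}}_\Omega[o\leftrightarrow z]}{m(d)}\asymp\frac{Z_\Omega(z)}{m(d)Z_\Omega}.
\]
As $m(d)\ge m(y)$, we obtain
\[
|F(z)|\lesssim(\delta/d)^{1/2}\frac{Z_\Omega(z)}{m(y)},\qquad|F(z)-F(z')|\lesssim(\delta/d)^{3/2}\frac{Z_\Omega(z)}{m(y)} .
\]
When $d=O(\delta)$ we bound the terms for $z$ and $z'$ separately by their weights. By \eqref{Zz}, the claim \eqref{bulk} follows once we know that, under the normalised weights with source $z$,
\begin{equation}\label{three}
\P[d\le t]\lesssim(t/y)^{3/4}.
\end{equation}

Condition on the strand of $z$. The rest of $B$ is an Ising model with one colour, say $+$, along this strand. Any other strand carries a $-$ path. Let $P(r,R)$ be the largest possible probability of a $-$ arm across $A(z;r,R)$, given the colours outside $B(z,R)$ and given that a prescribed path across the annulus is $+$. By monotonicity $P$ is submultiplicative.

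To bound $P(t/2,Mt)$, keep only a simple part of the $+$ path, running from $\partial B(z,Mt)$ until it first meets $B(z,t)$. Colour the outer circle $-$. This is a Dobrushin domain. By Beurling's estimate the $-$ arc has harmonic measure $\lesssim M^{-1/2}$ from $z$, and we may enlarge it to have measure $\asymp M^{-1/2}$. In half-plane coordinates, the arm forces the interface to come within $CM^{-1/2}$ of the point $1$. By Carath\'eodory compactness and (I3), $P(t/2,Mt)\lesssim M^{-5/6}$ once $t/\delta$ is large. Fixing a large $M$ and iterating proves \eqref{three}.

\smallskip
\emph{Step 2: the boundary.} Let $\alpha$ be the outermost monochromatic lower arch over $x$ in $B(x,d(x))$. Exactly one strand leaves the region under $\alpha$, so $\nu(x)$ does not depend on the colours there. By Lemma \ref{twoarm}, the probability that $\alpha$ is missing or within $t$ of $x$ is $\lesssim t/d(x)$. Now \eqref{mag} gives \eqref{bdry}.

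Let $z$ be the midpoint of the edge between the sites below $x$ and $x'=x+\delta$. Toggling the upper half of this edge identifies the configurations with colourings. The strand leaves $z$ upwards if $\sigma_x=\sigma_{x'}$, and downwards otherwise. Thus, with a fixed sign,
\[
\Psi(z)=\E\Bigl[\Bigl(\theta^{1/2}\,\frac{\sigma_x+\sigma_{x'}}2\pm i\theta^{-1/2}\,\frac{\sigma_x-\sigma_{x'}}2\Bigr)\nu\Bigr].
\]
The label here equals both $\nu(x)$ and $\nu(x')$ if there is a monochromatic arch over these points in $B(x,d(x))$. This fails with probability $\lesssim\delta/d(x)$. Writing $h(x)=\E[\sigma_x\nu(x)]$, we get
\[
\Psi(z)=\theta^{1/2}\,\frac{h(x)+h(x')}2\pm i\theta^{-1/2}\,\frac{h(x)-h(x')}2+O(\delta/d(x)).
\]
Multiply by $\delta^{-1/2}$ and integrate against a smooth function. The second term tends to $0$ by summation by parts, and the third is $O(\delta^{1/2}\log(1/\delta))$ for fixed $U$.

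\smallskip
\emph{Step 3: Stokes' formula.} Lemma \ref{CR} says that $\sum_k\overline{(e_k-v)}\,\Psi(e_k)=0$. Multiply by $\delta^{-1/2}\varphi(v)$, for a smooth $\varphi$ which need not vanish on $(-1,1)$, and sum over $v$. The top row gives the boundary term of Step 2. An interior edge with vector $e$ contributes, to leading order, a constant times
\[
\delta^{-1/2}\,\Psi\cdot\bigl(|e|^2\partial\varphi+\bar e^{\,2}\bar\partial\varphi\bigr).
\]
The three values of $\bar e^{\,2}$ at a vertex sum to zero. So by \eqref{bulk} the terms with $\bar\partial\varphi$ add up to $O(\delta^{1/4})$. The first bound in \eqref{bulk} gives weak compactness, and the limiting identity is Stokes' formula for an antiholomorphic function with the stated boundary value.
\end{proof}

We return to two variables, and write $\nu(x,y)$ for the label when $z=x$ and $w=y$ are seam edges.

\begin{lemma}\label{contour}
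For $\varphi\in C_c^\infty((-1,1))$ there is a constant $C_\varphi$, not depending on $U$, such that for all small $h>0$,
\[
\limsup_{\delta\to0}\Bigl|\iint_{0<y-x<h}\varphi(x)\,\delta^{-1/2}\,\E[\sigma_x\Im\nu(x,y)]\,dx\,dy\Bigr|\le C_\varphi h^2 .
\]
\end{lemma}

\begin{proof}
The function $\Phi(\cdot,w)$ is an average of functions $\Psi$, with respect to the law $P_w$ of the pairing made by the upper strands. We compare $P_w$ and $P_{w'}$ as in \cite{KhS}. Adding a short path from $w$ to $w'$ modulo $2$ is a bijection. It preserves the pairing unless the path meets a strand other than that of $w$. Given the strand of $w$, the rest of the upper half is percolation, and another strand carries an arm. So $P_w$ is H\"older in $w$ for the total variation distance, uniformly in $\delta$, locally on $\mathcal R\cup((-1,1)\setminus U)$.

By Lemmas \ref{CR} and \ref{limit} and Morera's theorem, $(\theta\delta)^{-1/2}\Phi(\bar\zeta,w)$ converges along subsequences to a function $F(\zeta,w)$ which is holomorphic on $\mathcal R\times\mathcal R$, with $|F|\lesssim(\Im\zeta)^{-1/2}$. Its boundary value $F(x,y)$ is the weak limit of $\delta^{-1/2}\E[\sigma_x\nu(x,y)]$.

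Extend $\varphi$ to $\mathcal R$ by $\tilde\varphi(x+iy)=\varphi(x)+iy\varphi'(x)$ times a cutoff in $y$, so that $|\bar\partial\tilde\varphi(\zeta)|\le C_\varphi\Im\zeta$. For almost every small real $t$, Stokes' formula gives
\[
K(t):=\int\varphi(x)F(x,x+t)\,dx=2i\iint_{\mathcal R}\bar\partial\tilde\varphi(\zeta)\,F(\zeta,\zeta+t)\,d^2\zeta .
\]
By Cauchy's estimate, $|\partial_wF(\zeta,\zeta+t)|\le C_\varphi(\Im\zeta)^{-3/2}$ on the support of $\tilde\varphi$. Hence $K$ is Lipschitz, with a constant that depends only on $\varphi$.

If no point of $U$ lies between $x$ and $y$, then $x$ can be joined to $y$ through the seam without crossing a strand, and $\nu(x,y)\in\{0,1\}$. So \eqref{bdry} gives $\Im K(t)\to0$ as $t\to0$. Therefore $|\Im K(t)|\le C_\varphi t$, and we integrate over $0<t<h$.
\end{proof}

\subsection{A uniform bound on pivotal probabilities}\label{pivsec}

Let $\alpha$ be a lower arch over $u\in\R$ at distance $d$ from $u$, and condition on its being $+$. Let $E_x$ be the event that its $+$ cluster in the lower half touches the seam between $x$ and $u$.

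\begin{lemma}\label{onearm}
\begin{enumerate}
\item $\E[\sigma_x1_{E_x}]\ge0$ for all $x$ under $\alpha$.
\item Suppose that $d$ has a positive limit as $\delta\to0$. Then every weak limit of $\delta^{-1/2}\E[\sigma_x1_{E_x}]$ is $\asymp|x-u|^{-1/3}d^{-1/6}$ for $|x-u|\le cd$.
\item In the limit $\delta\to0$, an arm across the lower half of $A(u;r,R)$ has probability $\lesssim(r/R)^{1/6}$, whatever the colours outside $B(u,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal the $+$ cluster $\mathcal K$ of $\alpha$. If $E_x$ fails, the site below $x$ lies on or under a revealed $-$ arch. So by \eqref{mag},
\begin{equation}\label{pos}
\E[\sigma_x1_{E_x}]=\E[\sigma_x]-\E[\sigma_x1_{E_x^c}]\ge\E[\sigma_x]+c\,\E\bigl[(\delta/\dist(x,\mathcal K))^{1/2}1_{E_x^c}\bigr].
\end{equation}
This proves (a).

For (b) take $u=0$ and $d=1$. Colour the seam $-$ near both feet of $\alpha$, and occupy the single seam edge $u$. The strand from $z$ ends at the right foot, at $u$, or at the left foot. Give these cases the labels $1$, $0$ and $e^{-i\pi/3}$, so that \eqref{triangle} holds. Then $\nu(x)=1_{E_x}$ for $x>0$, and $\nu(x)=e^{-i\pi/3}1_{E_x}$ for $x<0$. Apply Lemma \ref{limit} in a small ball around $0$, averaging over the colours outside it, and call the limit $\psi$. The function $k(\zeta)=\zeta^{1/3}\psi(\zeta)$ has real boundary values. It therefore extends by reflection, and $|k|,|k'|\le C$ near $0$. By \eqref{pos} and \eqref{mag}, $k(x)\ge c|x|^{1/3}$. So $k(0)\ge c|x|^{1/3}-C|x|$ for all small $x$, whence $k(0)\ge c'>0$. This proves (b).

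For (c) we may take $\alpha$ along $\partial B(u,R)$. Given that $\mathcal K$ reaches $B(u,r)$, there is a $-$ arch in $A(u;r/2,r)$ with probability at least $c$. Hence \eqref{pos} gives, for $|x-u|<r/2$,
\[
(\delta/r)^{1/2}\,\P[\mathcal K\text{ reaches }B(u,r)]\lesssim\E[\sigma_x1_{E_x}].
\]
Average over $x$ and use (b).
\end{proof}

For $u\in U$, let $J_u$ be the largest interval around $u$ in $I$ on which $s_u$ is constant. Let $r_u=\dist(u,\partial J_u)$, and let $\epsilon_u$ be the colour \emph{opposite} to that of $J_u$. Let $\G_u$ be the event that, for the seam $s_u$,
\begin{itemize}
\item no path of colour $\epsilon_u$ joins the two sides of $Q$ of colour $\epsilon_u$, but
\item paths of that colour join one of these sides to an upper arch and the other to a lower arch. Both arches have colour $\epsilon_u$, lie over $u$ in $\Lambda$, and have their feet in $J_u$.
\end{itemize}

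\begin{proposition}\label{sumrule}
For every non-negative $\varphi\in C_c^\infty((-1,1))$ there is a constant $C_\varphi$ such that, for every $U$,
\[
\limsup_{\delta\to0}\sum_{u\in U}\varphi(u)\,r_u^{-1/2}\,\P[\G_u]\le C_\varphi .
\]
\end{proposition}

\begin{proof}
Pass to a subsequence along which all $\P[\G_u]$ converge, and take $h$ much smaller than $\min_ur_u$. In Lemma \ref{contour} only the pairs with $x<u<y$ for some $u\in U$ contribute. For such a pair, the lower half sees an interval $(x,u)$ of colour $\epsilon_u$ inside $J_u$, and the upper half sees an interval $(u,y)$ of that colour. Let $f_1$ and $f_0$ be the crossing indicators when these two intervals are joined and are not joined. Then $f_1-f_0=\epsilon_u1_{\mathcal D}$, where $\mathcal D=\{f_1\ne f_0\}$.

Four strands leave the two intervals: downwards from $x$ and $u$, then upwards from $y$ and $u$, in counterclockwise order. Unless they lead to four different corners, $\nu=f_0=f_1$. If they lead to $a_m,\dots,a_{m+3}$, then $(\nu,f_0,f_1)$ equals $(e^{i\pi/3},1,0)$ for odd $m$ and $(e^{-i\pi/3},0,1)$ for even $m$. In all cases $\Im\nu=-\frac{\sqrt3}2(f_1-f_0)$. Lemma \ref{contour} therefore reads
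\begin{equation}\label{T}
\limsup_{\delta\to0}\sum_{u\in U}h^{-2}\iint_{x<u<y<x+h}\varphi(x)\,\delta^{-1/2}\,\E[\epsilon_u\sigma_x1_{\mathcal D}]\,dx\,dy\le C_\varphi .
\end{equation}

We bound each term from below. Say $\epsilon_u=+$. Consider arches over $u$ in $\Lambda\setminus B(u,2h)$ with feet in $J_u$. There are three cases.

\emph{There is no monochromatic lower arch.} This has probability $\lesssim h/r_u$ by Lemma \ref{twoarm}. By \eqref{bdry} the contribution to \eqref{T} is $O(h^{1/2}/r_u)$.

\emph{There is a $-$ lower arch but no $+$ one.} Then the interval $(x,u)$ is sealed off and $\mathcal D$ fails.

\emph{There is a $+$ lower arch.} Condition on the outermost one, $\alpha^-$, and on everything outside it. The seam under $\alpha^-$ is $-$ except for $(x,u)$. So $\mathcal D$ is either impossible or equal to $E_x$. By Lemma \ref{onearm}(a) the contribution is non-negative.

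Now suppose that $\G_u$ holds, and fix $d_0>0$ with $h\ll d_0\ll r_u$. The paths from the two arches to $\partial Q$ cannot use $J_u$. So they meet the outermost $+$ arches $\alpha^\pm$. For the same reason, if one of the outermost $+$ arches with feet in $J_u$ comes within $d_0$ of $u$, then there is an arm across a half of $A(u;d_0,r_u)$. This has probability $\lesssim(d_0/r_u)^c$. Otherwise the distances $d^\pm$ from $u$ to $\alpha^\pm$ lie in $[d_0,r_u]$. The event $\G_u$ is determined by the colours on and outside $\alpha^\pm$. Given these, $\mathcal D$ holds exactly when the cluster of $\alpha^-$ touches $(x,u)$ and the cluster of $\alpha^+$ touches $(u,y)$. The two halves are independent. By Lemma \ref{onearm}(b) and (P), the conditional expectation of $\delta^{-1/2}\sigma_x1_{\mathcal D}$ is in the limit
\[
\gtrsim|x-u|^{-1/3}(d^-)^{-1/6}\,|y-u|^{1/3}(d^+)^{-1/3}\ge r_u^{-1/2}\,\Bigl|\frac{y-u}{x-u}\Bigr|^{1/3}.
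\]
After integration in $x$ and $y$ this is uniform in the arches, because Lemma \ref{onearm}(b) and (P) hold along every sequence of arches. Insert this in \eqref{T}, let $h\to0$, and then let $d_0\to0$.
\end{proof}

\subsection{Comparison with a seam with doors}\label{doors}

Let $\lambda,\rho>0$ with $\lambda\rho^{1/2}\le1/10$. Let $\Pi$ be an independent Poisson process on $[-1,1-\rho]$ of intensity $\lambda\rho^{-1/2}$. The \emph{doors} are the intervals $[u,u+\rho]$, $u\in\Pi$. From now on $U=\Pi\cup(\Pi+\rho)$ in \eqref{junction}. So $s$ is $+$ outside the doors, and $-$ on every door that overlaps no other. By Lemma \ref{circuit}, for this seam a $-$ arm across $A(x;r,R)$ has probability $\lesssim(r/R)^c$, provided that $r\ge\rho$ and $[x-R,x+R]\subset I$.

In this section and the next, all upper bounds on probabilities refer to the upper limit as $\delta\to0$, with the other parameters fixed.

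Call $A(x;r,R)$ \emph{active} if both of its halves contain a $-$ arm, or if an interface crosses one of them. By (P) and Lemmas \ref{twoarm} and \ref{onearm}(c), this has probability $\lesssim(r/R)^{1/2}$. A door with midpoint $x$ is \emph{$t$-active} if $A(x;\rho,t/3)$ is active or empty. Given a disc, we cut a path in that disc into \emph{pieces} at its visits to doors and to the boundary of the disc.

\begin{lemma}\label{chain}
Let $I'\subset I$ be an interval of length $L$, let $\Delta$ be the disc with diameter $I'$, and let $\rho\le\eta\le L$. Outside an event of probability $\lesssim\lambda\eta^{1/2}+\lambda^2L(\eta/L)^c$, the following holds for the seam $s$. Every $-$ path in $\Delta$ between two points of $\partial\Delta$ can be replaced by one with the same ends, for which every visited door is $\eta$-active, is at distance more than $\eta$ from $\partial I'$, and is adjacent to two pieces of diameter more than $\eta$. For $\eta=L$ the new path visits no door.
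\end{lemma}

\begin{proof}
Choose a path with the given ends which visits as few doors as possible, each of them once. For a visited door with midpoint $x$, let $e(x)=\dist(x,\partial I')$. Let $t(x)$ be the minimum of $e(x)$ and the diameters of the two adjacent pieces. If the door overlaps another one, put $t(x)=\rho$ instead.

The door is $t(x)$-active. This is clear if the two pieces lie in different halves. If they lie in the same half, then a $-$ arch in $A(x;\rho,t(x)/3)$ would bypass the door, and a $+$ arch is impossible. So an interface crosses that half-annulus.

Take the visited door with the smallest $t(x)$, and suppose that $t(x)\le\eta$. Let $t\ge\rho$ be the dyadic scale of $t(x)\vee\rho$. One of two things happens.

\emph{We have $e(x)\le20t$.} The expected number of $t$-active doors this close to $\partial I'$ is $\lesssim\lambda\rho^{-1/2}t(\rho/t)^{1/2}=\lambda t^{1/2}$.

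\emph{There is a second $t$-active door within $4t$ of $x$}, and the path gives a $-$ arm across $A(x;10t,e(x))$. By mixing, two doors at distance $g\in[\rho,4t]$ are both $t$-active with probability $\lesssim(\rho/g)(g/t)^{1/2}$. So the expected number of such configurations is
\[
\lesssim\frac{\lambda^2}\rho\int_{I'}\Bigl(\frac t{e(x)}\Bigr)^c dx\int_0^{4t}\frac\rho{(gt)^{1/2}}\,dg\lesssim\lambda^2L(t/L)^c .
\]
Summing over dyadic $t\le\eta$ completes the proof.
\end{proof}

Let $\xi$ be the i.i.d.\ colouring of the seam in $I$.

\begin{lemma}\label{sandwich}
For fixed $\lambda$, the probability that $f(-s)\le f(\xi)\le f(s)$ fails tends to $0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Consider the $\eta$-active doors at distance more than $\eta$ from $\partial I$ for which $A(x;\rho,\eta/3)$ contains no $-$ circuit for the seam $\xi$. The absence of such a circuit is an increasing event, and the presence of $-$ arms is a decreasing one. By FKG and Lemmas \ref{twoarm} and \ref{circuit}, the expected number of these doors is
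\[
\lesssim\lambda\rho^{-1/2}\bigl((\rho/\eta)^{1/2+c}+\rho/\eta\bigr),
\]
which tends to $0$ with $\rho$. Suppose that there are none, and that the conclusion of Lemma \ref{chain} holds for $I'=I$. A $-$ crossing of $Q$ for $s$ then yields one for $\xi$, because the two pieces at each visited door meet the circuit around it. Letting $\eta\to0$ proves the second inequality. The first follows by exchanging the colours.
\end{proof}

\subsection{Moving the junction}

\begin{lemma}\label{fourarm}
Fix $\lambda,\eta,\eps>0$. For $|v|\le1-\eta$ and $\rho\le t\le\eta$, the probability that the seam $s_v$ admits four alternating arms across $A(v;t,\eta)$ is at most $C(\lambda,\eta,\eps)\,t^{1-\eps}$.
\end{lemma}

\begin{proof}
Consider $A(v;l,Ml)$, with $l\ge\rho$ so small that $Ml\le\eta$ and $\lambda(Ml)^{1/2}\le1/M$. Apply Lemma \ref{chain} to $[v-Ml,v-l]$, with its parameter $\eta$ equal to the length of this interval. Except with probability $\lesssim1/M$, the $-$ arms can be rerouted, keeping their ends, so as to avoid the doors there. So four alternating arms remain when these doors are removed. With the colours exchanged, we then remove the doors in $[v+l,v+Ml]$.

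The seam is now $+$ on the left and $-$ on the right. If both halves contained a monochromatic arch, there would be a circuit made of two monochromatic arcs, which excludes four alternating arms. So an interface crosses one of the halves. By Lemma \ref{twoarm}, four arms across $A(v;l,Ml)$ have probability $\lesssim1/M$. Fix a large $M$ and multiply over scales, using mixing.
\end{proof}

\begin{proposition}\label{gap}
We have $\displaystyle\lim_{\lambda\to\infty}\limsup_{\rho\to0}\limsup_{\delta\to0}\P[f(s)\ne f(-s)]=0$.
\end{proposition}

\begin{proof}
Call a site $v\in I$ a \emph{switch} if $f(s_{\cdot})$ changes when the junction passes it. If $f(s)\ne f(-s)$, there is a switch. A switch is pivotal, so it has four alternating arms to $\partial\Lambda$. Fix $\eta>0$.

\smallskip
\emph{Step 1: switches near the ends.} If the junction is within $\eta$ of $-1$, the seam to the right of $-1+\eta$ is $-s$. Apply Lemma \ref{circuit} in the dyadic annuli of $A(-1;2\eta,1)$, pretending that the seam to the left of $-1$ is $-$. Except with probability $\lesssim\eta^c$, we find a circuit with at most one $+$ site, which excludes two disjoint $+$ arms. The right end is symmetric. So a switch within $\eta$ of $\partial I$ has probability $\lesssim\eta^c$, uniformly in $\lambda$.

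\smallskip
\emph{Step 2: regular switches.} Put $r=\rho^{3/4}$. Call a switch $v$ with $|v|\le1-\eta$ \emph{regular} if there is no door within $r$ of it, and the two halves of $A(v;4\rho,r)$ are crossed by at most one interface in total. We use union bounds over grids of spacing $r$ and $\rho$, together with Lemmas \ref{twoarm} and \ref{fourarm}. They show that an irregular switch with $|v|\le1-\eta$ exists with probability at most
\[
C(\lambda,\eta,\eps)\Bigl(r^{-1}\cdot\lambda\rho^{-1/2}r\cdot r^{1-\eps}+\rho^{-1}\cdot(\rho/r)^{1+c}\cdot r^{1-\eps}\Bigr).
\]
For small $\eps$ this tends to $0$ with $\rho$.

\smallskip
\emph{Step 3: adding a door at a regular switch.} For $u\in I$, let $\G'_u$ be the event $\G_u$ for the door process $\Pi\cup\{u\}$. The seam in its definition is the colouring $s_{v'}$ of the original process, where $v'=u+\rho$.

Let $F_u^-$ be the event that the lower half of $B(u,2\rho)$ contains a $-$ arch over $u$ with feet to the left of $v'$, and a $-$ path joining this arch to the seam to the right of $v'$. It is produced by $-$ arches in $A(u;\rho/4,\rho/2)$ and in $A(u+0.7\rho;0.6\rho,0.7\rho)$. So it has probability at least $c$ given everything outside the lower half of $B(u,3\rho)$. Let $H_u^-$ be the event that $\G'_u$ holds after every recolouring of this half-ball which satisfies $F_u^-$. Define $F_u^+$ and $H_u^+$ in the same way in the upper half. Then
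\begin{equation}\label{GH}
\P[\G'_u]\gtrsim\P[H_u^-\cup H_u^+].
\end{equation}
We claim that if $v$ is a regular switch, then $H_u^-\cup H_u^+$ holds for all $u\in(v-\rho/2,v-\rho/4)$.

One half of $A(v;4\rho,r)$, say the lower one, contains a monochromatic arch $\beta$. For every junction under $\beta$, the region under $\beta$ is bounded by two monochromatic arcs, so its interior does not affect $f$. Hence $v$ remains a regular switch after any recolouring of the lower half of $B(u,3\rho)$. It suffices to show that $F_u^-$ implies $\G'_u$.

As $s=+$ near $v$, there is a $-$ crossing through $v$ just before the switch, and $f(s_{v'})=1$. Follow this crossing from each of its two ends until it first meets the seam in $[v,v+r)$. The two resulting paths are $-$ for the seam $s_{v'}$, and so is the segment $S=(v',v+r)$. A path that arrives at $[v,v']$ from below crosses $\beta$. Then $\beta$ is $-$, and joins that path to $S$. So a path which is not joined to $S$ arrives at $[v,v']$ from above. Its last crossing of the upper half-annulus lies in a $-$ cluster of that half-annulus which misses $S$. This cluster is bounded on its right by a crossing interface.

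The two paths are not joined to each other, since $f(s_{v'})=1$. So they cannot both be joined to $S$. They cannot both fail to be, since this would give two crossing interfaces. Thus exactly one is joined to $S$, and on $F_u^-$ it is joined to a lower $-$ arch over $u$ with feet in $(v-r,v')$. The cluster of the other path has no crossing interface on its left, so it touches the seam in $(v-r,v-4\rho)$. Together with the end of that path it contains an upper $-$ arch over $u$ with feet in $(v-r,v')$. This is $\G'_u$, and the claim is proved.

\smallskip
\emph{Step 4: conclusion.} Take $\varphi\ge0$ equal to $1$ on $[-1+\eta/2,1-\eta/2]$. By \eqref{GH} and the claim,
\[
\P[\text{there is a regular switch}]\lesssim\rho^{-1}\int\varphi(u)\,\P[\G'_u]\,du .
\]
For $u\in\Pi$ we have $r_u\le\rho$. Apply Proposition \ref{sumrule} to each realisation of $U$. The Mecke formula and Fatou's lemma give
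\[
\limsup_{\delta\to0}\ \lambda\rho^{-1/2}\int\varphi(u)\,\rho^{-1/2}\,\P[\G'_u]\,du\le C_\varphi .
\]
Altogether, $\limsup_\rho\limsup_\delta\P[f(s)\ne f(-s)]\lesssim\eta^c+C_\varphi/\lambda$. Let $\lambda\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{End of the proof}\label{concl}

Lemma \ref{sandwich} and Proposition \ref{gap} give
\begin{equation}\label{local}
\lim_{\lambda\to\infty}\limsup_{\rho\to0}\limsup_{\delta\to0}\P[f(\xi)\ne f(s)]=0,
\end{equation}
uniformly in $Q$ and in the fixed colours.

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $X$ be the finite set where $\R$ meets $\partial D$ or some $\partial Q_i$. First colour the seam $+$ within $\eta$ of $X$. This affects a crossing event only if some ball $B(x,\eta)$, $x\in X$, has arms of both colours to a fixed distance. By Lemma \ref{circuit} the probability of this is $\lesssim\eta^c$. For $x\in\partial D$ we use monotonicity, and bound the arm whose colour is opposite to that of the nearby boundary.

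Cut the rest of $D\cap\R$ into finitely many intervals $I_j$. Take them so short that the concentric discs of diameter $4|I_j|$ stay away from $\partial D$ and from all $\partial Q_i$. Replace the seam in $I_1,I_2,\dots$, one interval at a time, by independent rescaled copies of $s$. At each step and for each $Q_i$, either the disc misses $Q_i$, or \eqref{local} applies conditionally on the other colours. Choose $\eta$ small, then $\lambda$ large, and then $\rho$ small.
\end{proof}

\begin{remark}\label{robust}
The endpoints of the $I_j$ and the parameters $\lambda,\rho$ can be taken rational, so countably many laws of $s$ suffice for all quads. Also, \eqref{local} remains true when $s$ is replaced by its image under a fixed increasing diffeomorphism of $I$. This only multiplies the intensity and the lengths of the doors by smooth positive functions, and the proofs are unchanged except for constants.
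\end{remark}

\section{Proof of Theorem \ref{thm1}}\label{proof1}

\subsection{Seams with finitely many walls}\label{finite}

We use the theorem of Kemppainen and Smirnov \cite{KS}. Suppose that after every stopping time an unforced crossing of $A(z;r,R)$ has probability $\lesssim(r/R)^c$. Then the curves are tight, and every subsequential limit is a Loewner curve with strictly increasing capacity and a continuous driver. Moreover the drivers converge along with the curves.

The hypothesis holds for $\gamma^\delta$ and for the curves in the next lemma. Indeed, an unforced crossing gives an arm of one colour in a part of the annulus whose lateral boundary has the other colour. By monotonicity, its probability is bounded by Lemmas \ref{rsw} and \ref{circuit}.

The next lemma is the triangular lattice version of results of \cite{HK,Izy,BDH}. Boundary contacts are handled by the method of \cite{KS19}.

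\begin{lemma}\label{free}
Consider uniformly converging Jordan domains in the lower half, bounded by a segment $J$ of the seam, a possibly empty $+$ arc, and a $-$ arc. Colour $J$ with $+$, which does not affect the Ising measure. Then the interface converges to SLE$_3(-3/2)$, with force point at the common end of $J$ and the $+$ arc. Its excursions away from $J$ converge to those of the limit.
\end{lemma}

\begin{proof}
Let $g$ map the domain conformally or anticonformally onto $\HH$, sending $J$, the $+$ arc and the $-$ arc to $(-\infty,V)$, $(V,W)$ and $(W,\infty)$. We claim that, for any Carath\'eodory convergent sequence of such domains,
\begin{equation}\label{dipolar}
\delta^{-1/2}\E[\sigma_x]\to c\,|g'(x)|^{1/2}\,\frac{g(x)+W-2V}{(W-g(x))\sqrt{V-g(x)}}
\end{equation}
weakly on each part of $J$ that stays away from the rest of the boundary.

Insert a second free arc, with image $(x_2,x_3)$, between the two coloured arcs. Let $\Psi_\pm$ be the function of Lemma \ref{limit} with $\nu\equiv1$, when the first arc is $+$ and the second is $\pm$. These are order--disorder correlations. So their conjugates solve the four-arc boundary value problem of (I2), and their values at the ends of $J$ are the adjacent boundary spins \cite{CS,CCK}. Each of $\frac12(\Psi_+\pm\Psi_-)$ therefore vanishes at one end of $J$ and has unit value at the other. By monotonicity their limits are non-negative on $J$. Subtracting the two limits given by (I2), and using Lemma \ref{limit}, we find that the limit of $\delta^{-1/2}\E[\sigma_x]$ with the second arc $-$ is
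\[
c\,|g'|^{1/2}\,\frac{\sqrt{(x_2-V)(x_3-V)}-(V-g)}{\sqrt{(V-g)(x_2-g)(x_3-g)}} .
\]
Placing the new arc just to the left or just to the right of $W$ gives lower and upper bounds for the original magnetisation. Shrinking it proves \eqref{dipolar}. If $V=W$, the lower bound is the two-arc case of (I2).

Take a subsequential limit of the interface, with Loewner maps $g_t$ and driver $W_t$. By the second bound of Lemma \ref{twoarm} and a union bound, each contact of the limit with the interior of $J$ is a limit of lattice contacts. This gives the statement about excursions. It also shows that the image of the end of the remaining free arc converges to its continuum counterpart $V_t$. The process $V$ is continuous and non-increasing. We have $X:=W-V\ge0$, and $X\,dV=-2\,dt$ on $\{X>0\}$.

The conditional mean of $\sigma_x$ is a martingale, and it is $O(\delta^{1/2})$ while the curve stays away from $x$. So the right side of \eqref{dipolar}, evaluated at $(g_t,W_t,V_t)$, is a local martingale. Expand it as $x\to-\infty$, using $g_t(x)=x+2t/x+O(x^{-2})$. The first two non-constant coefficients show that
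\[
N=W-\tfrac34V\qquad\text{and}\qquad N^2+NV-\tfrac18V^2-t
\]
are continuous local martingales. As $X=N-V/4$, It\^o's formula gives $d\langle N\rangle=dt-X\,dV$. The zero set of the semimartingale $X$ carries no quadratic variation, so it has Lebesgue measure zero. Thus $\langle N\rangle_t=3t$ and $d(X^2)=2X\,dN+4\,dt$. Hence $X^2/3$ is the squared Bessel process of dimension $4/3$ driven by $N/\sqrt3$, and $V=4(N-X)$. This identifies the limit.
\end{proof}

\begin{lemma}\label{walls}
Give the seam a fixed colouring $s$ with finitely many walls. Then the interface from $a^\delta$ to $b^\delta$ converges in law to a curve $\gamma^s$. For $\phi$ as in Theorem \ref{thm1}(b), the curve $\phi(\gamma^s)$ is the limit in $D'$ for the seam $s\circ\phi^{-1}$.
\end{lemma}

\begin{proof}
The interface is a concatenation of boundedly many strands of the two independent halves, running between changes of boundary colour. The upper strands converge by (P).

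In the lower half, run the curve of Lemma \ref{free}. Its limit is simple and almost surely misses the walls. So each wall lies under an excursion, which cuts off a Jordan domain with a monochromatic Ising boundary condition. Call this domain a pocket. In each pocket containing a wall, run the curve again with the colours exchanged, and iterate. Every finite stage converges, and its limit is conformally invariant. By the crossing estimates, the number of interfaces of diameter at least $\eps$ is tight. So after a bounded number of stages, with high probability, each remaining pocket has diameter less than $\eps$ and contains one wall.

At an end of an excursion over a wall, a strand either continues along the same curve or turns into the pocket. The colour of the seam at that point decides which. Hence, outside the last pockets, the lower strands are finite concatenations of parts of the explored curves, by a rule that is continuous at almost every limit configuration.
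\end{proof}

\subsection{Proof of convergence and conformal invariance}

Let $\gamma$ and $\gamma'$ be two subsequential limits. They may come from different values of $p$ and different approximations, and $\gamma'$ may be the pull-back by $\phi$ of a limit in $D'$. We show that they have the same law. This proves (a) and (b).

In the chart $(\HH,0,\infty)$, consider polygonal crosscuts $\Gamma$ which separate $0$ from $\infty$ and meet the image of the line finitely often. Let $H_\Gamma$ be the point where a curve first hits $\Gamma$. In a continuous family of disjoint crosscuts, all but countably many are almost surely crossed as soon as they are hit. So we can choose a countable dense set of crosscuts for which $H_\Gamma$ is almost surely continuous at $\gamma$, at $\gamma'$, and at $\gamma^s$ for each of the countably many laws of $s$ in Remark \ref{robust}.

The event that $H_\Gamma(\gamma^\delta)$ lies to the right of a given point of $\Gamma$ is a crossing event. Its quad has as corners $a$, the two ends of $\Gamma$, and the given point. Take finitely many such events and $\eps>0$. By Theorem \ref{thm2} and Remark \ref{robust}, one law of $s$ approximates them within $\eps$ for both sequences of models, where in $D'$ we use $s\circ\phi^{-1}$. By Lemma \ref{walls} the two approximations have the same limit. Hence $(H_\Gamma(\gamma))_\Gamma$ and $(H_\Gamma(\gamma'))_\Gamma$ have the same law. Couple the two curves so that these sequences agree.

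Let $K_t$ and $K'_t$ be the hulls, and let $t$ be a time at which $\gamma$ visits a point for the first time. Take crosscuts that shrink down to $K_t$. Capacity is strictly increasing, so their hitting points converge to $\gamma_t$. Hence there is a time $t'$ with $K'_{t'}\subset K_t$ and $\gamma'_{t'}=\gamma_t$. The same argument for $\gamma'$ at time $t'$ gives a time $t''$ with $K_{t''}\subset K'_{t'}$ and $\gamma_{t''}=\gamma_t$. So $t''\le t'\le t$, and the choice of $t$ forces equality. Such times $t$ are dense, and therefore $\gamma=\gamma'$. \qed

\subsection{Proof of the local form of the driver}

Fix $t$, and condition on lattice pasts $\gamma^\delta|_{[0,t]}$ converging to a past with $\gamma_t\in D\setminus\R$. For small $r$, an arc $\ell_r$ of $\partial B(\gamma_t,r)$ separates the tip from $b$ in the remaining domain. It cuts off a neighbourhood $N_r$ of the tip. The boundary is locally connected, so the diameter of $N_r$ tends to $0$ with $r$. Fix $r$ so that $N_r$ stays away from the line, and let $r'\ll r$.

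Reveal the colours outside $N_r$. Follow each interface entering through $\ell_r$ until it returns or reaches $\ell_{r'}$. At least one reaches $\ell_{r'}$. Given the leftmost one, any further crossing is unforced. So, except with probability $\lesssim(r'/r)^c$, there is exactly one.

In that case the unexplored component at the tip is a Dobrushin domain which contains $N_{r'}$, and in which the model is pure percolation or pure Ising. We apply (P) or (I3) there. Outside the exceptional event, the limit curve up to $\ell_{r'}$ is thus a mixture of chordal SLE$_{\kappa(\gamma_t)}$ curves in subdomains containing $N_{r'}$. By the coordinate change formula \cite[Section 4.6]{Law}, the driver of each of these in the full domain is, for a positive time, $\sqrt{\kappa(\gamma_t)}$ times a Brownian motion plus a drift with bounded derivative. The drift disappears under the scaling in (c). Letting $\eps\to0$ and then $r'\to0$ proves (c). \qed

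\end{document}
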